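\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\cst}{\mathrm{C}^*}
\newcommand{\tens}{\otimes}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\q}{\mathrm{q}}
\newcommand{\qa}{\mathrm{qa}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\orac}{\mathrm{o}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\CSP}{CSP}

\begin{document}

\title[NP-complete problems with easy entangled versions]{NP-complete constraint satisfaction problems with easy entangled versions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a digraph whose homomorphism problem is NP-complete and whose quantum homomorphism problem is first-order definable. This answers negatively the question whether every NP-complete constraint satisfaction problem has an undecidable entangled version. We also show that no algorithm can tell the templates with an easy entangled problem from those with an undecidable one.
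\end{abstract}

\maketitle

\section{Introduction}

The constraint satisfaction problem of a finite structure $A$, called the template, asks whether a given finite structure has a homomorphism to $A$. By the theorem of Bulatov and Zhuk (\cite{bulatov,zhuk}) it is either solvable in polynomial time or NP-complete, according to a decidable algebraic property of $A$. In the \emph{entangled} version of the problem each variable is assigned a projective measurement with outcomes in $A$.

Entangled problems are often much harder than classical ones. Slofstra proved undecidability for linear equations over $\ZZ_2$ (\cite{slof1,slof2}), and reductions of Ji and Harris carry it over to $3$-colouring (\cite{ji,harris}). Boolean templates were studied in \cite{aks,ps}. Culf and Mastel proved in \cite{cm} that the entangled problem is undecidable for all NP-complete Boolean templates and for a wide class of NP-complete templates on larger domains. Further cases, among them the odd cycles, were settled in \cite{cdvz,cjm}. On the other side, for templates of bounded width entanglement changes nothing, so the problem stays in P (\cite{bz,ciardo}).

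These results leave the following question open (cf.~\cite{cm,cdvz}).
\begin{center}
\emph{Is the entangled version of every NP-complete constraint satisfaction problem undecidable?}
\end{center}
More generally, one may ask whether bounded width is the only source of decidability. It was shown in \cite{cdvz} that the usual method of proof, based on commutativity gadgets, fails for some NP-complete templates. To our knowledge no such template was known to have a decidable entangled problem.

We will show that both questions have a negative answer, already for digraphs. Entanglement can lower the complexity from NP-complete to first-order, and two pairs of entangled qubits suffice for this. Moreover bounded width cannot be replaced by any other decidable property of the template. Thus there is no effective analogue of the Bulatov--Zhuk theorem for entangled problems.

The construction is elementary. The template has many sorts, and it contains a switch which turns a hard problem on or off. A fixed Boolean system forces the switch on unless that system has a solution. If it has one, then every well-sorted instance can be solved by using one fixed measurement for each sort. Our digraphs are acyclic, so we prove nothing about undirected graphs. Nor do we address whether an entangled problem can be decidable without being in P.

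\subsection{Terminology}

\subsubsection{Models}
We use four models, indexed by $t\in\{\cl,\q,\qa,\qc\}$. A \emph{$t$-algebra} is, respectively, the algebra $\CC$, a matrix algebra $M_n$, the tracial ultrapower $\cR^\omega$ of the hyperfinite $\mathrm{II}_1$ factor, or a unital $\cst$-algebra with a faithful tracial state. Each of these embeds unitally into an algebra of the next kind. We need two more standard facts. If $M$ is a $t$-algebra and $e\in M$ is a non-zero projection, then $eMe$ is isomorphic to a $t$-algebra. If $t\neq\cl$, the same is true of $M_4\tens M$.

A \emph{measurement} in $M$ with outcomes in a finite set $F$ is a family $(p(a))_{a\in F}$ of projections with sum $\I$. These projections are necessarily pairwise orthogonal. The measurement is \emph{constant} with value $a$ if $p(a)=\I$.

\subsubsection{Entangled problems}
A \emph{template} is a non-empty finite relational structure $A$ with finitely many relations, each of positive arity. A \emph{digraph} is a finite structure with one binary relation; loops are allowed. Let $X$ be a finite structure with the signature of $A$. A \emph{homomorphism $X\to A$ in $M$} assigns to each $x\in X$ a measurement $p(x,\cdot)$ in $M$ with outcomes in $A$, so that for every relation symbol $R$
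\[
p(x_1,a_1)\cdots p(x_n,a_n)=0\qquad\text{whenever }(x_1,\dots,x_n)\in R^X\text{ and }(a_1,\dots,a_n)\notin R^A.
\]
It is \emph{oracular} if, in addition, measurements of variables which occur in a common tuple commute. We write $\CSP_t(A)$ for the class of those $X$ which have a homomorphism to $A$ in some $t$-algebra, and $\CSP^\orac_t(A)$ for the class of those which have an oracular one. For $t=\cl$ both are the classical problem $\CSP(A)$. The two definitions go back to \cite{mr} and \cite{abdz}, respectively. They describe perfect strategies in the corresponding nonlocal games.

A class of digraphs has \emph{finite tree duality} if there are finitely many oriented trees such that $X$ belongs to the class exactly when none of them has a classical homomorphism to $X$. Such a class is first-order definable. In particular it can be recognized in polynomial time.

\subsubsection{Boolean systems}
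A \emph{Boolean system} $\Sigma$ consists of finitely many variables and finitely many constraints $(V,S)$. Here $V$ is a non-empty set of variables and $S\subset\{0,1\}^V$ is given as a list. For a projection $P$ put $P^1=P$ and $P^0=\I-P$. A \emph{solution} of $\Sigma$ in $M$ assigns a projection $P_z\in M$ to each variable $z$, so that for every constraint $(V,S)$ the projections $P_z$ with $z\in V$ commute and
\[
\prod_{z\in V}P_z^{s(z)}=0\qquad\text{for all }s\in\{0,1\}^V\setminus S.
\]
We call $\Sigma$ \emph{$t$-solvable} if it has a solution in a $t$-algebra.

\subsection{Statement of main results}

\begin{thm}\label{main}
From a Boolean system $\Sigma$ one can compute an acyclic digraph $D_\Sigma$ such that for each $t\in\{\cl,\q,\qa,\qc\}$ we have $\CSP_t(D_\Sigma)=\CSP^\orac_t(D_\Sigma)$ and the following holds.
\begin{enumerate}
\item\label{easy} If $\Sigma$ has a solution in a $t$-algebra $M$, then $\CSP_t(D_\Sigma)$ has finite tree duality. The trees do not depend on $t$, and every member of the class has an oracular homomorphism to $D_\Sigma$ in $M$.
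\item\label{hard} If $\Sigma$ is not $t$-solvable, then $t$-solvability of arbitrary Boolean systems reduces to $\CSP_t(D_\Sigma)$ in polynomial time. Hence $\CSP_t(D_\Sigma)$ is NP-complete if $t=\cl$ and undecidable otherwise.
\end{enumerate}
\end{thm}

\begin{cor}\label{counter}
There is a digraph $D$ with $916$ vertices such that $\CSP(D)$ is NP-complete, while the six problems $\CSP_t(D)$ and $\CSP^\orac_t(D)$ with $t\in\{\q,\qa,\qc\}$ coincide and have finite tree duality. Each of their positive instances has an oracular homomorphism to $D$ in $M_2\tens M_2$.
\end{cor}

\begin{cor}\label{meta}
Fix $t\in\{\q,\qa,\qc\}$. No algorithm accepts all digraphs $D$ for which $\CSP_t(D)$ has finite tree duality and rejects all those for which $\CSP_t(D)$ is undecidable. The same is true for $\CSP^\orac_t$.
\end{cor}

\begin{cor}\label{models}
There is a digraph $D_1$ such that $\CSP_\q(D_1)$ is undecidable and $\CSP_\qa(D_1)$ has finite tree duality. There is a digraph $D_2$ such that $\CSP_\qa(D_2)$ is undecidable and $\CSP_\qc(D_2)$ has finite tree duality.
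\end{cor}

These statements are proved in Section \ref{switch}. In Section \ref{nonor} we give two more examples for the non-oracular problem. One has an undecidable oracular problem, and the other has a transitive automorphism group. In Section \ref{last} we show that every oracular entangled problem is equivalent to the entangled problem of an NP-complete digraph.

\subsection{Tools from the theory of nonlocal games}

\begin{thm}\label{known}
\noindent
\begin{enumerate}
\item\label{k1} For each $t\in\{\q,\qa,\qc\}$ it is undecidable whether a Boolean system is $t$-solvable.
\item\label{k2} Some Boolean system is $\qa$-solvable and not $\q$-solvable.
\item\label{k3} Some Boolean system is $\qc$-solvable and not $\qa$-solvable.
\end{enumerate}
\end{thm}

Statements \eqref{k1} and \eqref{k2} are due to Slofstra (\cite{slof1,slof2}). He states them for perfect strategies in linear system games, and the translation into solutions is given in \cite{clm,cls,kps}. Statement \eqref{k3} is a consequence of $\mathrm{MIP}^*=\mathrm{RE}$ (\cite{jnvwy}, see \cite{ps}). Corollary \ref{counter} does not depend on Theorem \ref{known}.

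We also need a standard normal form (cf.~\cite{ji,aks}). A \emph{NAND system} is a finite set of \emph{wires} with a list of triples $(u,v,w)$ of wires, not necessarily distinct. A solution assigns a projection $P_u$ to each wire, so that $P_uP_v=P_vP_u$ and $P_w=\I-P_uP_v$ for every listed triple.

\begin{lem}\label{nand}
From a Boolean system one can compute in polynomial time a NAND system which has solutions in exactly the same algebras.
\end{lem}

\begin{proof}
Start with one wire for each variable. For each constraint $(V,S)$ add the following triples.
\begin{itemize}
\item For all $u,v\in V$, a triple $(u,v,w)$ with a new wire $w$.
\item The gates of a NAND circuit of polynomial size which computes the indicator function of $S$ from the inputs $V$. Each gate has a new output wire, and the output of the circuit is called $o$.
\item For one $u\in V$, the triples $(u,u,u')$ and $(u,u',o)$ with a new wire $u'$.
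\end{itemize}
The first group can be satisfied exactly when the $P_z$ with $z\in V$ commute. In that case the second group has a unique solution, which lies in the commutative unital algebra they generate, and
\[
P_o=\sum_{s\in S}\prod_{z\in V}P_z^{s(z)}.
\]
The last group says that $P_{u'}=\I-P_u$ and $P_o=\I$.
\end{proof}

\section{Layered systems and their digraphs}\label{layered}

\subsection{Layered systems}

\begin{lem}\label{push}
Let $p$ and $p'$ be measurements in $M$ with outcomes in $F$ and $F'$, and let $f\colon F\to F'$. Then $p(a)p'(b)=0$ for all $a,b$ with $b\neq f(a)$ if and only if
\begin{equation}\label{image}
p'(b)=\sum_{a\in f^{-1}(b)}p(a)\qquad\text{for all }b\in F'.
\end{equation}
In this case $p$ and $p'$ commute.
\end{lem}

\begin{proof}
The first condition gives $p(a)=\sum_bp(a)p'(b)=p(a)p'(f(a))$. Inserting this into $p'(b)=\sum_ap(a)p'(b)$ yields \eqref{image}. The other assertions hold because the $p(a)$ are pairwise orthogonal.
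\end{proof}

When \eqref{image} holds we call $p'$ the \emph{image} of $p$ under $f$.

A \emph{layered system} $L$ consists of non-empty finite sets $F_1,\dots,F_k$, a set $E$ of pairs $(i,j)$ with $1\leq i<j\leq k$, and a map $f_{i,j}\colon F_i\to F_j$ for each $(i,j)\in E$. The numbers $1,\dots,k$ are called \emph{sorts}. An \emph{instance} of $L$ is a digraph $Y$ with a sort assigned to each vertex, such that the pair of sorts of every arc lies in $E$. A \emph{solution} of $Y$ in $M$ assigns to each vertex $y$ of sort $i$ a measurement $p(y,\cdot)$ with outcomes in $F_i$. For each arc $y\to y'$ with sorts $(i,j)$ we require that $p(y',\cdot)$ be the image of $p(y,\cdot)$ under $f_{i,j}$.

The \emph{generic instance} has one vertex of each sort and one arc for each element of $E$. If it has a solution in $M$, then so does every instance: give each vertex the measurement of its sort.

\subsection{The digraph of a layered system}

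We will record sorts by positions on long directed paths. Classical encodings of templates as digraphs were given in \cite{fv,bdjn}. The one below is chosen so that it forces no commutation between unrelated sorts. Its auxiliary vertices follow the idea of the Gallai--Roy theorem and of duals of trees (\cite{nt}).

Put $m=2k-1$ and call $1,\dots,m$ \emph{levels}. Let $G_{2i-1}=F_i$, and let $G_h$ be a one-element set for even $h$. A pair $(h,h')$ of levels is \emph{allowed} if $h'=h+1$, or if $(h,h')=(2i-1,2j-1)$ with $(i,j)\in E$. The digraph $D(L)$ has two kinds of vertices, and each vertex $v$ carries numbers $\ell(v)\leq r(v)$:
\begin{itemize}
\item \emph{pinned} vertices $v=(h,a)$ with $a\in G_h$, for which $\ell(v)=r(v)=h$;
\item \emph{free} vertices $v=[h,h']$ with $1\leq h<h'\leq m$, for which $\ell(v)=h$ and $r(v)=h'$.
\end{itemize}
The arcs between pinned vertices are all arcs $(h,a)\to(h+1,b)$, together with the arcs
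\[
(2i-1,a)\longrightarrow\bigl(2j-1,f_{i,j}(a)\bigr)\qquad\bigl((i,j)\in E,\ a\in F_i\bigr).
\]
If at least one of $v,w$ is free, then $v\to w$ is an arc exactly when
\begin{equation}\label{mono}
\ell(v)<\ell(w)\quad\text{and}\quad r(v)<r(w).
\end{equation}
Every arc satisfies \eqref{mono}, so $D(L)$ is acyclic.

Now let $X$ be a digraph with no directed walk on $m+1$ vertices, where vertices are counted with repetition. For $x\in X$ let $\ell(x)$ be the largest number of vertices of a directed walk ending at $x$. Define $r(x)$ by letting $m+1-r(x)$ be the largest number of vertices of a directed walk starting at $x$. Joining two such walks shows that $1\leq\ell(x)\leq r(x)\leq m$. The arcs of $X$ also satisfy \eqref{mono}.

We call $x$ \emph{tight of level $h$} if $\ell(x)=r(x)=h$. Equivalently, $x$ is the $h$-th vertex of a directed walk on $m$ vertices. A digraph $X$ is \emph{admissible} if it has no directed walk on $m+1$ vertices and the pair of levels of each arc between tight vertices is allowed. For admissible $X$ let $X^\circ$ be the subdigraph induced on the tight vertices of odd level. It is an instance of $L$, in which level $2i-1$ corresponds to sort $i$.

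\begin{prop}\label{duality}
The class of admissible digraphs has finite tree duality.
\end{prop}

\begin{proof}
The first tree is the directed path on $m+1$ vertices. For each pair $h<h'$ which is not allowed we take one more tree. It consists of two disjoint directed paths on $m$ vertices and an arc from the $h$-th vertex of the first to the $h'$-th vertex of the second. Suppose that the first tree does not map to $X$. Then the tree of $(h,h')$ maps to $X$ exactly when $X$ has an arc from a tight vertex of level $h$ to one of level $h'$. By \eqref{mono} there are no such arcs with $h\geq h'$.
\end{proof}

\begin{prop}\label{transfer}
For a digraph $X$ and a $t$-algebra $M$ the following are equivalent:
\begin{enumerate}
\item\label{t1} there is a homomorphism $X\to D(L)$ in $M$;
\item\label{t2} $X$ is admissible and $X^\circ$ has a solution in $M$;
\item\label{t3} there is an oracular homomorphism $X\to D(L)$ in $M$.
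\end{enumerate}
\end{prop}

\begin{proof}
Clearly \eqref{t3} implies \eqref{t1}.

Assume \eqref{t1}. Let $p(x,v)\neq0$ and let $x\to y$ be an arc. Since $p(x,v)=\sum_wp(x,v)p(y,w)$, one of these products is non-zero. So there is an arc $v\to w$ with $p(y,w)\neq0$. The same argument applies to arcs entering $x$. By induction, for each directed walk starting or ending at $x$ there is a directed walk of the same length in $D(L)$ starting or ending, respectively, at $v$.

Every $x$ has some $v$ with $p(x,v)\neq0$. It follows from \eqref{mono} that $X$ has no directed walk on $m+1$ vertices, and that
\begin{equation}\label{support}
p(x,v)\neq0\quad\Longrightarrow\quad\ell(x)\leq\ell(v)\leq r(v)\leq r(x).
\end{equation}
In particular the measurement of a tight vertex of level $h$ is supported on $\{h\}\times G_h$. An arc between tight vertices therefore gives an arc between pinned vertices of the same levels, so $X$ is admissible. By Lemma \ref{push} the measurements of the vertices of $X^\circ$ form a solution of $X^\circ$. This proves \eqref{t2}.

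Assume \eqref{t2}. On $X^\circ$ use the given solution. To a tight vertex of even level $h$ assign the constant measurement at the only pinned vertex of level $h$. To a vertex $x$ which is not tight assign the constant measurement with value $[\ell(x),r(x)]$. In all cases $p(x,v)\neq0$ implies $\ell(v)=\ell(x)$ and $r(v)=r(x)$.

Let $x\to y$ be an arc of $X$. If it lies in $X^\circ$, then Lemma \ref{push} gives the required relations and the commutation. Otherwise, by admissibility, either one of $x,y$ is not tight, or they are tight of consecutive levels. In both cases one of the two measurements is constant. Moreover $v\to w$ is an arc whenever $p(x,v)\neq0$ and $p(y,w)\neq0$. This proves \eqref{t3}.
\end{proof}

Every instance $Y$ of $L$ arises in this way, up to isolated vertices. For each $y\in Y$ of sort $i$ add $m-1$ new vertices, forming with $y$ a directed path on $m$ vertices in which $y$ has position $2i-1$. Denote the resulting digraph by $\widehat{Y}$.

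\begin{cor}\label{hat}
$Y$ has a solution in a $t$-algebra $M$ if and only if there is a homomorphism $\widehat{Y}\to D(L)$ in $M$.
\end{cor}

\begin{proof}
The position on the added paths strictly increases along every arc of $\widehat{Y}$. So there is no directed walk on $m+1$ vertices, and every vertex is tight with level equal to its position. Thus $\widehat{Y}$ is admissible. The instance $\widehat{Y}^\circ$ is $Y$ together with isolated vertices, to which we may assign constant measurements. Now apply Proposition \ref{transfer}.
\end{proof}

\section{Templates with a switch}\label{switch}

\subsection{The construction}

Fix a Boolean system $\Sigma$ and two new symbols $\bot$ and $*$. The layered system $L_\Sigma$ has the following sorts, numbered from top to bottom.
\begin{center}
\begin{tabular}{ll}
sort & set\\
\hline
one sort for each constraint $(V,S)$ of $\Sigma$ & $S\cup\{\bot\}$\\
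one sort for each variable $z$ of $\Sigma$ & $\{0,1,\bot\}$\\
gate & $\{0,1\}^2\cup\{*\}$\\
first, second and third port & $\{0,1,*\}$\\
wire & $\{0,1,*\}$\\
switch & $\{\mathrm{off},\mathrm{on}\}$
\end{tabular}
\end{center}
Its maps are as follows.
\begin{itemize}
\item From a constraint $(V,S)$ to each variable $z\in V$: $s\mapsto s(z)$ and $\bot\mapsto\bot$.
\item From each variable to the switch: $0,1\mapsto\mathrm{off}$ and $\bot\mapsto\mathrm{on}$.
\item From the gate to the three ports: $(a,b)$ is sent to $a$, $b$ and $1-ab$, respectively, and $*\mapsto*$.
\item From each port to the wire: the identity.
\item From the wire to the switch: $0,1\mapsto\mathrm{on}$ and $*\mapsto\mathrm{off}$.
\end{itemize}
We put $D_\Sigma=D(L_\Sigma)$.

\begin{proof}[Proof of Theorem \ref{main}]
The equality $\CSP_t(D_\Sigma)=\CSP_t^\orac(D_\Sigma)$ is part of Proposition \ref{transfer}.

\smallskip\noindent\underline{Step 1: the solvable case.}
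Let $(P_z)$ be a solution of $\Sigma$ in $M$. We solve the generic instance of $L_\Sigma$. For a variable $z$ and a constraint $C=(V,S)$ put
\[
p(z,b)=P_z^b\quad(b=0,1),\qquad p(C,s)=\prod_{z\in V}P_z^{s(z)}\quad(s\in S),\qquad p(z,\bot)=p(C,\bot)=0.
\]
By the definition of a solution, $p(C,\cdot)$ is a measurement with images $p(z,\cdot)$ for $z\in V$. Give the switch the constant value off. Give the gate, the ports and the wire the constant value $*$. Then all maps of $L_\Sigma$ are respected.

Hence every instance of $L_\Sigma$ has a solution in $M$. By Proposition \ref{transfer}, $\CSP_t(D_\Sigma)$ is the class of admissible digraphs, and each of them has an oracular homomorphism to $D_\Sigma$ in $M$. Together with Proposition \ref{duality} this proves statement \eqref{easy}.

\smallskip\noindent\underline{Step 2: the reduction.}
Given a NAND system $N$, we build an instance $Y_N$ of $L_\Sigma$. Its \emph{control part} is the part of the generic instance induced on the constraints of $\Sigma$, the variables of $\Sigma$ and the switch. We call the switch vertex $g$. For each wire of $N$ we add a vertex of the wire sort with an arc to $g$. For each triple $(u_1,u_2,u_3)$ of $N$ we add a gate vertex and three port vertices, with arcs from the gate to the $i$-th port and from the $i$-th port to $u_i$.

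Let $(P_u)$ be a solution of $N$. Give $g$ the constant value on, and give the rest of the control part the constant value $\bot$. For wires and gates put
\[
p(u,b)=P_u^b,\qquad p\bigl((u_1,u_2,u_3),(a,b)\bigr)=P_{u_1}^aP_{u_2}^b,
\]
with the zero projection for the outcome $*$. Give each port the measurement of its wire. This is a solution of $Y_N$ in the same algebra.

\smallskip\noindent\underline{Step 3: the switch is forced.}
Conversely let $p$ be a solution of $Y_N$ in a $t$-algebra $M$, and put $e=p(g,\mathrm{off})$. The arcs of the control part give
\[
p(z,0)+p(z,1)=e\qquad\text{and}\qquad p(z,b)=\sum_{s\in S,\ s(z)=b}p(C,s).
\]
The first formula holds for every variable $z$. The second holds for every constraint $C=(V,S)$, every $z\in V$ and $b=0,1$. Thus the projections $p(z,b)$ with $z\in V$ commute, and $\prod_{z\in V}p(z,s(z))=0$ for $s\notin S$. If $e\neq0$, the projections $P_z=p(z,1)$ therefore form a solution of $\Sigma$ in $eMe$. So if $\Sigma$ is not $t$-solvable, then $e=0$.

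\smallskip\noindent\underline{Step 4: conclusion.}
Suppose that $e=0$. Then $p(u,*)=e=0$ for every wire $u$. Following the arcs backwards, the outcome $*$ has zero projection at every port and every gate. Put $P_u=p(u,1)$, and let $Q$ be the measurement at the gate of a triple $(u_1,u_2,u_3)$. Then
\[
P_{u_1}=Q(1,0)+Q(1,1),\qquad P_{u_2}=Q(0,1)+Q(1,1),\qquad P_{u_3}=\I-Q(1,1).
\]
So $(P_u)$ is a solution of $N$.

By Corollary \ref{hat} we conclude that, if $\Sigma$ is not $t$-solvable, then $N$ has a solution in a $t$-algebra exactly when $\widehat{Y_N}\in\CSP_t(D_\Sigma)$. With Lemma \ref{nand} this gives the reduction in statement \eqref{hard}. For $t=\cl$ the problem being reduced contains 3SAT, and $\CSP(D_\Sigma)$ lies in NP. For $t\neq\cl$ we apply Theorem \ref{known}\eqref{k1}.
\end{proof}

\subsection{Consequences}\label{conseq}

Let $\Sigma_0$ be the magic square of Mermin and Peres (\cite{mermin,peres}). Its nine variables form a $3\times3$ array. Its six constraints say that the sum of the last column is odd, and that the sums of the rows and of the other two columns are even. Adding all entries in two ways shows that $\Sigma_0$ is not $\cl$-solvable. On the other hand consider the array of products of Pauli matrices
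\[
\begin{matrix}
\I\tens\sigma_z&\sigma_z\tens\I&\sigma_z\tens\sigma_z\\
\sigma_x\tens\I&\I\tens\sigma_x&\sigma_x\tens\sigma_x\\
\sigma_x\tens\sigma_z&\sigma_z\tens\sigma_x&\sigma_y\tens\sigma_y
\end{matrix}
\]
The entries of each row and of each column commute. Their product is $-\I$ for the last column and $\I$ otherwise. Replacing each entry $U$ by $\frac12(\I-U)$ gives a solution of $\Sigma_0$ in $M_2\tens M_2$.

\begin{proof}[Proof of Corollary \ref{counter}]
Apply Theorem \ref{main} to $\Sigma_0$. It remains to count vertices. The system $L_{\Sigma_0}$ has $21$ sorts, so $m=41$. Its sets have $6\cdot5+9\cdot3+5+4\cdot3+2=76$ elements in total. There are $20$ even levels and $\binom{41}{2}=820$ free vertices, which makes $916$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{meta} and \ref{models}]
An algorithm as in Corollary \ref{meta}, run on $D_\Sigma$, would decide whether $\Sigma$ is $t$-solvable. This contradicts Theorem \ref{known}\eqref{k1}. For Corollary \ref{models} apply Theorem \ref{main} to the systems from statements \eqref{k2} and \eqref{k3} of Theorem \ref{known}.
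\end{proof}

\begin{rem}
The classical complexity of a template is determined by its polymorphisms, so it is unchanged when we add a relation defined by a primitive positive formula. Add to $D=D_{\Sigma_0}$ the unary relation consisting of the single vertex $(41,\mathrm{on})$. This relation has such a definition: by Steps 2 and 3 it is the set of classical values of $g$ in the control part with its attached paths. Imposing it on $g$ forces $e=0$ in every model. By Steps 2 and 4, all six entangled problems of the expanded template are undecidable. Thus naming one element, without changing the polymorphisms, can turn a first-order entangled problem into an undecidable one.
\end{rem}

\section{The non-oracular case}\label{nonor}

\subsection{A digraph with a single obstruction}

If commutation is not required, the free vertices can be dropped. Let $D'$ be the digraph on the $96$ pinned vertices of $D_{\Sigma_0}$ which has an arc $(h,a)\to(h',b)$ whenever $h<h'$, except when $(h,h')=(2i-1,2j-1)$ with $(i,j)\in E$ and $b\neq f_{i,j}(a)$.

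\begin{prop}
The problem $\CSP(D')$ is NP-complete. For $t\neq\cl$ the class $\CSP_t(D')$ consists of the digraphs with no directed walk on $42$ vertices, whereas $\CSP_t^\orac(D')$ is undecidable.
\end{prop}

\begin{proof}
Levels increase along the arcs of $D'$. So, as in the proof of Proposition \ref{transfer}, a digraph $X$ with a homomorphism to $D'$ in any $t$-algebra has no directed walk on $42$ vertices, and \eqref{support} holds. Conversely let $X$ have no such walk. The solution of the generic instance from Step 1 gives a measurement in $M_4$ for each odd level, and we use the constant one for each even level. Assign to $x$ the measurement of level $\ell(x)$. By Lemma \ref{push} this is a homomorphism $X\to D'$ in $M_4$.

For the hardness statements let $t$ be any of the four models and let $N$ be a NAND system. In $\widehat{Y_N}$ join each two of the nine variable vertices of the control part by an arc from the lower level to the higher one. Call the result $X_N$.

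A solution of $N$ gives an oracular homomorphism $\widehat{Y_N}\to D'$, by Step 2 with constant measurements on the added paths. The nine vertices have constant measurements, and no pair of their sorts lies in $E$. So this is also an oracular homomorphism $X_N\to D'$.

Conversely, by \eqref{support} and Lemma \ref{push}, an oracular homomorphism $X_N\to D'$ restricts to a solution of $Y_N$ in which the nine measurements commute. Suppose that $e\neq0$. Then the solution of $\Sigma_0$ found in Step 3 generates a commutative unital $\cst$-subalgebra of $eMe$. A character of this algebra gives a classical solution of $\Sigma_0$, which is impossible. So $e=0$, and Step 4 gives a solution of $N$. Thus $t$-solvability of Boolean systems reduces to $\CSP^\orac_t(D')$ in polynomial time.
\end{proof}

\subsection{A template with a transitive automorphism group}

In the examples above different elements of the template play different roles. This is not necessary. Let $G$ be the group $\{1,-1\}^{12}$, and let $S\subset G$ be the set of vectors with sum zero. The template $H$ has domain $G\times\ZZ_{12}$ and one binary relation for each $s\in S$, namely
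\[
R_s=\bigl\{\bigl((x,a),(xs,b)\bigr)\;\big|\;x\in G,\ a\neq b\bigr\}.
\]
Translations of $G$ and permutations of $\ZZ_{12}$ are automorphisms of $H$, and together they act transitively.

Let $\Omega$ be the graph on $G$ in which orthogonal vectors are adjacent. Its chromatic number is larger than $12$ (\cite{gn}). We also use its quantum $12$-colouring from \cite{ahks}. Put $\zeta=\mathrm{e}^{2\pi\mathrm{i}/12}$ and let $P(x,a)\in M_{12}$ be the projection onto the line spanned by $(x_j\zeta^{aj})_{j=1}^{12}$. Then $P(x,\cdot)$ is a measurement, and $P(x,a)P(xs,a)=0$ for all $s\in S$.

Call a structure $X$ \emph{consistent} if there is a map $\varphi\colon X\to G$ with $\varphi(y')=\varphi(y)s$ whenever $(y,y')\in R_s^X$. This is tested in polynomial time by fixing one value in each connected component and propagating it.

\begin{prop}
The problem $\CSP(H)$ is NP-complete. For $t\neq\cl$ the class $\CSP_t(H)$ consists of the consistent structures.
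\end{prop}

\begin{proof}
If $X$ is consistent, then $p\bigl(y,(x,a)\bigr)=\delta_{x,\varphi(y)}P(x,a)$ is a homomorphism $X\to H$ in $M_{12}$. Conversely let $p$ be a homomorphism in any $t$-algebra, and put $Q(y,x)=\sum_ap\bigl(y,(x,a)\bigr)$. By Lemma \ref{push} we have $Q(y',xs)=Q(y,x)$ for $(y,y')\in R_s^X$. In each connected component choose one non-zero projection $Q_0=Q(y_0,x_0)$. For each $y$ in this component there is an $x$ with $Q(y,x)=Q_0$, and it is unique by orthogonality. Taking $\varphi(y)=x$ shows that $X$ is consistent.

Classically, $X$ maps to $H$ exactly when it is consistent and its underlying graph is $12$-colourable. We reduce from $12$-colouring by a critical subgraph argument, as in the study of restricted homomorphism problems (cf.~\cite{bhm}). Let $\Gamma$ be an edge-minimal subgraph of $\Omega$ which is not $12$-colourable. Let $\Gamma'$ be obtained from it by deleting one edge $uv$. Then $\Gamma'$ is $12$-colourable, every $12$-colouring of it gives $u$ and $v$ the same colour, and this colour can be prescribed.

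Given a graph $Z$, take a copy $\Gamma'_z$ of $\Gamma'$ for each vertex $z$. Orient the edges of $Z$ arbitrarily, and for each arc $z\to z'$ join $u_z$ to $v_{z'}$. The resulting graph is $12$-colourable exactly when $Z$ is. The map $\varphi$ which forgets the index $z$ is a homomorphism from it to $\Omega$. Putting each edge $(y,y')$ into the relation $R_{\varphi(y)\varphi(y')}$ therefore gives a consistent structure. It maps to $H$ exactly when $Z$ is $12$-colourable.
\end{proof}

\section{General templates}\label{last}

We end by showing that NP-completeness of a template puts no restriction on the complexity of its oracular entangled problem. The first statement below is an entangled counterpart of the reduction to digraphs of Feder and Vardi (\cite{fv}). Equivalence means equivalence under polynomial-time Turing reductions.

\begin{thm}
For every template $A$ there are acyclic digraphs $D_A$ and $D_A^+$ with the following properties.
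\begin{enumerate}
\item For every $t$, the problem $\CSP^\orac_t(A)$ is equivalent to $\CSP_t(D_A)=\CSP^\orac_t(D_A)$.
\item For $t\neq\cl$, it is also equivalent to $\CSP_t(D_A^+)=\CSP^\orac_t(D_A^+)$, while $\CSP(D_A^+)$ is NP-complete.
\end{enumerate}
\end{thm}

\begin{proof}
Instances which use an empty relation of $A$ can be rejected at once, so we may assume that all relations are non-empty. Define a layered system $L_A$ as follows. For each relation $R$ it has a sort with set $R^A$. For each $R$ and each position $i$ of $R$ it has a port sort with set $A$. Finally it has one wire sort with set $A$. The maps are the coordinate projections from $R^A$ to its ports and the identities from the ports to the wire sort. Put $D_A=D(L_A)$. By Section \ref{layered}, $\CSP_t(D_A)=\CSP^\orac_t(D_A)$ is equivalent to the problem of deciding whether an instance of $L_A$ has a solution in a $t$-algebra.

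Commuting measurements $p_1,\dots,p_n$ with outcomes in $A$ satisfy $R$ exactly when their joint measurement $(a_1,\dots,a_n)\mapsto p_1(a_1)\cdots p_n(a_n)$ is supported on $R^A$. Conversely, the images of a measurement on $R^A$ under the coordinate projections commute and satisfy $R$. This gives reductions in both directions.

Given a structure $X$, take a wire vertex for each element. For each tuple of each $R^X$ take a vertex of sort $R$, joined through new ports to the entries of the tuple. The solutions of this instance correspond to the oracular homomorphisms $X\to A$.

Given an instance $Y$ of $L_A$, take its port and wire vertices, together with a symbol $(y,i)$ for each vertex $y$ of a sort $R$ and each position $i$ of $R$. Identify the two ends of each arc from a port to a wire. Identify $(y,i)$ with every $i$-th port which receives an arc from $y$. On the quotient put the tuple $\bigl((y,1),\dots,(y,n)\bigr)$ into the relation $R$, for each $y$ of sort $R$. The oracular homomorphisms from this structure to $A$ correspond to the solutions of $Y$. This proves the first statement.

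For the second, let $L^+$ be the disjoint union of $L_A$ and $L_{\Sigma_0}$, and put $D_A^+=D(L^+)$. An instance of $L^+$ is the disjoint union of an instance of $L_A$ and an instance of $L_{\Sigma_0}$. The latter always has a solution in $M_4$. So if the former has a solution in $M$, the union has one in $M_4\tens M$. For $t\neq\cl$ the union is therefore solvable in a $t$-algebra exactly when its $L_A$ part is. For $t=\cl$ the instances of $L_{\Sigma_0}$ alone give an NP-hard problem, by the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abdz}
{\sc S.~Abramsky, R.S.~Barbosa, N.~de Silva \& O.~Zapata:} The quantum monad on relational structures. In \emph{Proceedings of MFCS 2017.}
\bibitem{aks}
{\sc A.~Atserias, Ph.G.~Kolaitis \& S.~Severini:} Generalized satisfiability problems via operator assignments. \emph{J.~Comput.~System Sci.} \textbf{105} (2019), 171--198.
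\bibitem{ahks}
{\sc D.~Avis, J.~Hasegawa, Y.~Kikuchi \& Y.~Sasaki:} A quantum protocol to win the graph colouring game on all Hadamard graphs. \emph{IEICE Trans.~Fundamentals} \textbf{E89-A} (2006), 1378--1381.
\bibitem{bhm}
{\sc R.C.~Brewster, P.~Hell \& G.~MacGillivray:} The complexity of restricted graph homomorphisms. \emph{Discrete Math.} \textbf{167/168} (1997), 145--154.
\bibitem{bulatov}
{\sc A.A.~Bulatov:} A dichotomy theorem for nonuniform CSPs. In \emph{Proceedings of FOCS 2017,} pp.~319--330.
\bibitem{bz}
{\sc A.A.~Bulatov \& S.~\v{Z}ivn\'y:} Satisfiability of commutative vs.~non-commutative CSPs. In \emph{Proceedings of ICALP 2025.}
\bibitem{bdjn}
{\sc J.~Bul\'{\i}n, D.~Deli\'c, M.~Jackson \& T.~Niven:} A finer reduction of constraint problems to digraphs. \emph{Log.~Methods Comput.~Sci.} \textbf{11} no.~4 (2015).
\bibitem{ciardo}
{\sc L.~Ciardo:} Quantum advantage and CSP complexity. In \emph{Proceedings of LICS 2024.}
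\bibitem{cjm}
{\sc L.~Ciardo, G.~Joubert \& A.~Mottet:} Quantum polymorphisms and the complexity of quantum constraint satisfaction. Preprint (2025).
\bibitem{cls}
{\sc R.~Cleve, L.~Liu \& W.~Slofstra:} Perfect commuting-operator strategies for linear system games. \emph{J.~Math.~Phys.} \textbf{58} (2017), 012202.
\bibitem{clm}
{\sc R.~Cleve \& R.~Mittal:} Characterization of binary constraint system games. In \emph{Proceedings of ICALP 2014,} pp.~320--331.
\bibitem{cdvz}
{\sc E.~Culf, J.~van Dobben de Bruyn, M.~Vernooij \& P.~Zeman:} Existence and nonexistence of commutativity gadgets for entangled CSPs. Preprint (2025).
\bibitem{cm}
{\sc E.~Culf \& K.~Mastel:} RE-completeness of entangled constraint satisfaction problems. arXiv:2410.21223.
\bibitem{fv}
{\sc T.~Feder \& M.Y.~Vardi:} The computational structure of monotone monadic SNP and constraint satisfaction: a study through Datalog and group theory. \emph{SIAM J.~Comput.} \textbf{28} (1998), 57--104.
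\bibitem{gn}
{\sc C.D.~Godsil \& M.W.~Newman:} Coloring an orthogonality graph. \emph{SIAM J.~Discrete Math.} \textbf{22} (2008), 683--692.
\bibitem{harris}
{\sc S.J.~Harris:} Universality of graph homomorphism games and the quantum coloring problem. \emph{Ann.~Henri Poincar\'e} \textbf{25} (2024).
\bibitem{ji}
{\sc Z.~Ji:} Binary constraint system games and locally commutative reductions. arXiv:1310.3794.
\bibitem{jnvwy}
{\sc Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright \& H.~Yuen:} $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.
\bibitem{kps}
{\sc S.-J.~Kim, V.~Paulsen \& C.~Schafhauser:} A synchronous game for binary constraint systems. \emph{J.~Math.~Phys.} \textbf{59} (2018), 032201.
\bibitem{mr}
{\sc L.~Man\v{c}inska \& D.E.~Roberson:} Quantum homomorphisms. \emph{J.~Combin.~Theory Ser.~B} \textbf{118} (2016), 228--267.
\bibitem{mermin}
{\sc N.D.~Mermin:} Simple unified form for the major no-hidden-variables theorems. \emph{Phys.~Rev.~Lett.} \textbf{65} (1990), 3373--3376.
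\bibitem{nt}
{\sc J.~Ne\v{s}et\v{r}il \& C.~Tardif:} Duality theorems for finite structures (characterising gaps and good characterisations). \emph{J.~Combin.~Theory Ser.~B} \textbf{80} (2000), 80--97.
\bibitem{ps}
{\sc C.~Paddock \& W.~Slofstra:} Satisfiability problems and algebras of boolean constraint system games. arXiv:2310.07901.
\bibitem{peres}
{\sc A.~Peres:} Incompatible results of quantum measurements. \emph{Phys.~Lett.~A} \textbf{151} (1990), 107--108.
\bibitem{slof1}
{\sc W.~Slofstra:} The set of quantum correlations is not closed. \emph{Forum Math.~Pi} \textbf{7} (2019), e1.
\bibitem{slof2}
{\sc W.~Slofstra:} Tsirelson's problem and an embedding theorem for groups arising from non-local games. \emph{J.~Amer.~Math.~Soc.} \textbf{33} (2020), 1--56.
\bibitem{zhuk}
{\sc D.~Zhuk:} A proof of the CSP dichotomy conjecture. \emph{J.~ACM} \textbf{67} no.~5 (2020), Art.~30.
\end{thebibliography}
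\end{document}
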